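\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Sub-parabolic mass concentration]{Sub-parabolic mass concentration in the $L^2$-critical nonlinear Schr\"odinger equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite time blowup in $H^1(\R^d)$ for the focusing $L^2$-critical nonlinear Schr\"odinger equation, with no assumption on the mass, symmetry or decay of the data. For $d\ge2$ we prove that all of the singular mass lies within distance $o(\sqrt{T-t})$ of finitely many fixed points, at all times $t\uparrow T$. For $d\ge1$ we prove that $\sqrt{T-t}\,\|\nabla u(t)\|_{L^2}\to\infty$, and that this quantity is at most $K$ on only a bounded number of dyadic time scales, uniformly among solutions of bounded mass. Both results rest on a new a priori estimate, which holds although the energy is not coercive: the mass density is H\"older continuous of order $1/2$ in time for the Wasserstein distance.
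\end{abstract}

\maketitle

\section{Introduction}

A solution of the $L^2$-critical Schr\"odinger equation that blows up must concentrate mass. This article is about the size of the region into which the mass collapses, and about whether the collapse is visible at all times or only along a sequence. The equation is
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^{4/d}u=0,\qquad u(0)=u_0\in H^1(\R^d),
\end{equation}
which is the cubic equation when $d=2$. Set $q=2+4/d$. The flow conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E=\tfrac12\|\nabla u\|_{L^2}^2-\tfrac1q\|u\|_{L^q}^q ,
\]
and it commutes with the scaling $u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda x)$. If the maximal time of existence $T$ is finite, then $\|\nabla u(t)\|_{L^2}\gtrsim(T-t)^{-1/2}$; see \cite{Caz}. We denote by $Q$ the ground state, that is, the positive radial solution of $\Delta Q-Q+Q^{1+4/d}=0$ in $H^1$.

Blowup solutions in $H^1$ concentrate at least the mass of $Q$ \cite{MT,Nawa}. Bourgain \cite{Bou} showed that for $L^2(\R^2)$ data some mass concentrates in a window of the parabolic size $\sqrt{T-t}$. Colliander, Raynor, Sulem and Wright \cite{CRSW} recovered the ground state mass for radial data slightly below $H^1$, in a larger window and along a sequence of times. They drew attention to both limitations: the width of the window, and the lack of any relation between the times at which blowup is fastest and those at which it is slowest. The ground state threshold for $L^2$ data was later established in \cite{KTV,Dod}.

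For mass slightly above that of $Q$, and under a spectral property of $Q$, Merle and Rapha\"el \cite{MR1,MR2} showed that the collapse is always strictly faster than parabolic. For arbitrary mass there are two recent advances. Kwak and Kwon \cite{KK} proved that every $L^2$ blowup solution concentrates the ground state mass in some ball of radius $o(\sqrt{T-t})$, along a sequence of times. For radial solutions and $d\ge2$ they also proved convergence outside such a ball at all times, together with a time-averaged log-log bound. Zhang \cite{Zh} proved the mass decomposition conjecture of \cite{MR2}. His theorem states that for each $H^1$ blowup solution there are $u^*\in L^2$, a nonempty finite set $S=\{x_j\}$ and masses $m_j\ge\|Q\|_{L^2}^2$ such that, as $t\uparrow T$,
\begin{equation}\label{zhang}
|u(t)|^2\rightharpoonup|u^*|^2+\sum_j m_j\delta_{x_j},\qquad \|u(t)-u^*\|_{L^2(\dist(x,S)>r)}\to0
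\end{equation}
for each fixed $r>0$.

Without symmetry, these results give no rate at which the mass $m_j$ approaches $x_j$. That mass might consist of several bubbles moving around $x_j$ and exchanging radiation. The gradient might also return to its self-similar size infinitely often. We show that all the singular mass is confined to a sub-parabolic window, and that such returns do not occur.

\begin{theorem}\label{main}
Let $d\ge2$, and let $u$ be an $H^1$ solution of \eqref{nls} that blows up at $T<\infty$. Let $u^*$, $S=\{x_j\}$ and $m_j\ge\|Q\|_{L^2}^2$ be as in \eqref{zhang}. There is a function $R(t)=o(\sqrt{T-t})$ such that, for every $j$,
\[
\lim_{t\uparrow T}\int_{|x-x_j|<R(t)}|u(t,x)|^2dx=m_j,\qquad
\lim_{t\uparrow T}\|u(t)-u^*\|_{L^2(\dist(x,S)>R(t))}=0 .
\]
\end{theorem}

Our statement about the blowup rate is uniform in the solution.

\begin{theorem}\label{rate}
Let $d\ge1$ and $M,K>0$. There is $N=N(d,M,K)$ with the following property. Suppose that an $H^1$ solution of mass at most $M$ blows up at $T<\infty$, and let $0<\tau_0\le T$ satisfy $E\tau_0\le1$. Then the set of times at which
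\[
\sqrt{T-t}\,\|\nabla u(t)\|_{L^2}\le K
\]
meets at most $N$ of the intervals $[T-2^{-k}\tau_0,T-2^{-k-1}\tau_0)$, $k\ge0$. In particular, every $H^1$ blowup solution satisfies
\[
\lim_{t\uparrow T}\sqrt{T-t}\,\|\nabla u(t)\|_{L^2}=\infty .
\]
\end{theorem}

The main tool is an a priori bound on how far mass can travel. For two finite positive measures of equal mass, the Kantorovich--Wasserstein distance is
\[
\W(\mu,\mu')=\sup\Big\{\int f\,d\mu-\int f\,d\mu' : f\text{ bounded},\ \|\nabla f\|_{L^\infty}\le1\Big\}.
\]

\begin{theorem}\label{transport}
Let $d\ge1$ and $E_+=\max(E,0)$. Every $H^1$ solution of \eqref{nls} of mass at most $M$ satisfies, for all $t,t'$ in its lifespan,
\[
\W\big(|u(t)|^2,|u(t')|^2\big)\le C(d,M)\big(|t-t'|^{1/2}+E_+^{1/2}|t-t'|\big).
\]
\end{theorem}

Below the ground state mass this is immediate, because the energy controls the gradient. The point is that it holds for every mass, uniformly up to the blowup time.

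Theorem \ref{transport} gives compactness for the parabolic rescalings of $u$ about a blowup point. A limit emits no radiation, and unique continuation confines its regular part to the convex hull of its point masses. Unique continuation stops there, since the point masses move along curves that are only H\"older continuous. We show that for $d\ge2$ a vertex of the hull is a removable singularity. Removing the vertices one at a time, we find that the regular part vanishes. A virial argument then forces all the point masses to sit at the origin.

Section \ref{s2} derives Theorems \ref{main} and \ref{rate} from Theorem \ref{transport} and two propositions. Section \ref{s3} proves the first proposition and Theorem \ref{transport}, and Section \ref{s4} proves the second.

\begin{remark}
Two ingredients are adapted from recent work. Zhang \cite{Zh} absorbs the nonlinear term of a localized virial identity, of the kind used in \cite{OT}, by Strichartz estimates, and he selects the centers by an extremal principle. We need a scale-invariant form of this, with constants independent of the configuration of centers. The exclusion of non-radiating limits by Carleman inequalities and the pseudoconformal symmetry follows \cite{KK}; see also \cite{EKPV}. We use \eqref{zhang} only in the last step of the proof of Theorem \ref{main}.
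\end{remark}

\begin{remark}
The log-log solutions of \cite{MR2} show that in general $R(t)$ cannot be taken to be $(T-t)^{1/2+\eta}$ with $\eta>0$. Our proof gives no rate for $R(t)/\sqrt{T-t}$. It uses conservation of energy, so it does not cover nonradial data below $H^1$. The hypothesis $d\ge2$ is needed only in Lemma \ref{remove}. For $d=1$, Theorem \ref{transport} still gives Theorem \ref{main} for any $R(t)\to0$ with $R(t)/\sqrt{T-t}\to\infty$.
\end{remark}

\begin{remark}
Throughout, $M$ is an upper bound for the mass. The constants $C$ and $c$ depend only on $d$ and $M$ unless stated otherwise. We write $\rho(t)=|u(t)|^2$ and also regard $\rho(t)$ as a measure. The open $r$-neighborhood of a point or set $G$ is $B(G,r)$, and $|x|_A=\dist(x,A)$, which is $+\infty$ if $A$ is empty.
\end{remark}

\section{Mass concentration}\label{s2}

We use two elementary inequalities repeatedly. First, the test function $(1-|x|_G/r)_+$ gives
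\begin{equation}\label{sets}
\mu(G)\le\mu'(B(G,r))+r^{-1}\W(\mu,\mu').
\end{equation}
Second, if $\Omega$ is a ball, cube or annulus of fixed shape and size $r$, the Gagliardo--Nirenberg inequality reads
\begin{equation}\label{GN}
\int_\Omega|f|^q\le C(d)\Big(\int_\Omega|f|^2\Big)^{2/d}\int_\Omega\big(|\nabla f|^2+r^{-2}|f|^2\big).
\end{equation}
On a half-space it holds without the last term.

Fix a nondecreasing $C^3$ function $\eta$ that vanishes on $[0,1]$, equals $(s-1)^4$ for $s$ slightly larger than $1$, and equals $1$ on $[2,\infty)$. Put
\[
\psi(s)=\int_0^s2\sigma(1-\eta(\sigma))\,d\sigma .
\]
Then $\psi(s)=s^2$ on $[0,1]$, and $\psi$ equals a constant $\psi_\infty\in(1,4)$ on $[2,\infty]$. Call a finite set $A$ \emph{separated} if its points are at mutual distance at least $8$. For such $A$ define
\begin{gather*}
V_A(t)=\int\psi(|x|_A)\rho(t,x)\,dx,\qquad D_A(t)=\int_{|x|_A>3/2}|\nabla u(t,x)|^2dx,\\
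Y_A(t)=\int_{1<|x|_A<3}\rho(t,x)\,dx+\int_{|x|_A>2}\big[\rho(t)(B(x,1))\big]^{2/d}\rho(t,x)\,dx .
\end{gather*}

\begin{proposition}\label{virial}
There is $\ep_0=\ep_0(d)>0$ with the following property. Let $A$ be separated, and suppose that for all $t\in J=[t_1,t_2]$
\begin{equation}\label{small}
\sup_x\rho(t)\big(B(x,1)\setminus B(A,1)\big)\le\ep_0 .
\end{equation}
Then
\[
V_A'(t_2)-V_A'(t_1)+c\int_JD_A\,dt\le16E|J|+C(1+|J|)\sup_JY_A .
\]
\end{proposition}

We may take $\ep_0$ as small as we like, depending on $d$. We fix it and set $\ep=\ep_0/40$.

Suppose that a solution exists up to a finite time $T$. By Theorem \ref{transport}, $\rho(t)$ converges narrowly as $t\uparrow T$ to a \emph{terminal measure} $\nu$, and
\begin{equation}\label{terminal}
\W(\rho(t),\nu)\le C\sqrt{T-t}\qquad\text{when } E_+(T-t)\le1 .
\end{equation}

A \emph{parabolic sequence} is a sequence of $H^1$ solutions $u_n$ on $[-T_n,0)$ such that
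\begin{itemize}
\item the masses are at most $M$, $T_n\to\infty$, and the energies satisfy $E(u_n)T_n\le1$;
\item the terminal measures $\nu_n$ converge vaguely to $m\delta_0$ for some $m>0$.
\end{itemize}
By Theorem \ref{transport} and the Arzel\`a--Ascoli theorem, along a subsequence $\rho_n(t)=|u_n(t)|^2$ converges vaguely to a measure $\mu_t$, locally uniformly in $t<0$. We call $(\mu_t)$ a \emph{parabolic limit} and set $\mu_0=m\delta_0$. The bound of Theorem \ref{transport} passes to the limit for compactly supported test functions. Testing against wide cutoffs, we obtain for $t,t'\le0$
\begin{equation}\label{limit}
\mu_t(\R^d)=m,\qquad \W(\mu_t,\mu_{t'})\le C|t-t'|^{1/2},\qquad\int|x|\,d\mu_t\le C|t|^{1/2}.
\end{equation}

\begin{proposition}\label{rigid}
Let $(\mu_t)$ be a parabolic limit.
\begin{enumerate}
\item[(i)] For every $t<0$, $\mu_t$ has an atom of mass at least $\ep$.
\item[(ii)] If $d\ge2$, then $\mu_t$ has finite support for all $t$ in a dense open subset of $(-\infty,0)$.
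\item[(iii)] If all $\mu_t$, $t<0$, are supported in one finite set, then $\mu_t=m\delta_0$ for all $t$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
There are four steps.

\smallskip
\noindent{\bf a. The atoms of the terminal measure.}
This step holds for all $d\ge1$. We claim that $\nu$ has an atom of mass at least $\ep$. If not, there is $r>0$ such that $\nu(B(x,2r))\le2\ep$ for all $x$. By \eqref{sets} and \eqref{terminal}, $\rho(t)(B(x,r))\le3\ep$ for all $x$ and all $t$ near $T$. Summing \eqref{GN} over small cubes and using the energy, we find that $\|\nabla u(t)\|_{L^2}$ is bounded. This contradicts blowup.

Let $\tau_n\downarrow0$ and set
\[
u_n(t,x)=\tau_n^{d/4}u(T+\tau_nt,\sqrt{\tau_n}\,x).
\]
If $x_*$ is any atom of $\nu$, the translates $u_n(t,x+x_*/\sqrt{\tau_n})$ form a parabolic sequence with $m=\nu(\{x_*\})$. Hence $m\ge\ep$ by Proposition \ref{rigid}(i). So $\nu$ has finitely many atoms $x_j$, with masses $m_j$.

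\smallskip
\noindent{\bf b. A time at which the limits are atomic.}
Pass to a subsequence along which we obtain a parabolic limit $(\mu^j_t)$ about each point $x_j^n=x_j/\sqrt{\tau_n}$. Our goal is to show that
\begin{equation}\label{goal}
\mu_t^j=m_j\delta_0\qquad\text{for all } j\text{ and all } t<0 .
\end{equation}
By Proposition \ref{rigid}(ii) there is $t_0<0$ such that each $\mu^j_{t_0}$ has a finite support $A^j$. Multiplying $\tau_n$ by a small constant does not affect \eqref{goal}, so we may assume that each $A^j$ is separated. Then $A_n=\bigcup_j(x_j^n+A^j)$ is separated for large $n$. Define
\[
y(t)=\sum_j\int\psi(|x|_{A^j})\,d\mu_t^j .
\]
This function is continuous and nonnegative, and $y(t_0)=0$. Since $\psi_\infty-\psi(|x|_{A^j})$ has compact support, the functional $V_{A_n}(t)$ of $u_n$ converges to $y(t)$ plus a constant.

\smallskip
\noindent{\bf c. Atomic configurations persist.}
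Let $J\subset(-\infty,0)$ be a compact interval on which $y\le\ep_0/2$. For large $L$ put $G_n=\bigcup_jB(x_j^n,L)$. Uniformly in $t\in J$,
\[
\rho_n(t)\big(B(G_n,1)\setminus B(A_n,1)\big)\le y(t)+o(1).
\]
For $x\notin G_n$, \eqref{sets} and \eqref{terminal} give
\[
\rho_n(t)(B(x,1))\le\nu_n(B(x,L/2))+C_J/L=o(1)+C_J/L .
\]
The $o(1)$ is uniform in $x$, because $\nu-\sum m_j\delta_{x_j}$ is a finite measure without atoms. Thus $u_n$ satisfies \eqref{small} with $A=A_n$ on $J$ for large $n$. Letting $n\to\infty$ and then $L\to\infty$, we also get
\[
\limsup_n\sup_JY_{A_n}\le C\sup_Jy .
\]

Suppose now that $y(t_1)=0$. Apply Proposition \ref{virial} on $[t_1-s,t_1+s]$, integrate over $0<s<\sigma$, and let $n\to\infty$. Since $E(u_n)\to0$, we obtain for all small $\sigma$
\[
y(t_1+\sigma)+y(t_1-\sigma)\le C\sigma\sup_{|t-t_1|\le\sigma}y(t).
\]
Therefore $y=0$ near $t_1$. The zero set of $y$ is open, closed and nonempty, so $y\equiv0$ on $(-\infty,0)$. Thus $\mu^j_t$ is supported in $A^j$ for all $t<0$, and Proposition \ref{rigid}(iii) gives \eqref{goal}.

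\smallskip
\noindent{\bf d. Return to the original solution.}
The sequence $\tau_n$ was arbitrary. Hence \eqref{goal} at $t=-1$ shows that
\[
\rho(t)\big(B(x_j,\kappa\sqrt{T-t})\big)\to m_j\qquad\text{as } t\uparrow T,\quad\text{for each }\kappa>0.
\]
A diagonal argument yields $R(t)=o(\sqrt{T-t})$ satisfying the first assertion of the theorem. By \eqref{zhang}, $\nu=|u^*|^2+\sum m_j\delta_{x_j}$. So for small $r$ the mass of $u(t)$ in $\{R(t)<|x|_S\le r\}$ is at most $\int_{B(S,2r)}|u^*|^2+o(1)$. Combining this with the convergence in $\{|x|_S>r\}$ from \eqref{zhang}, and letting $r\to0$, we get the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Let $x_*$ be an atom of $\nu$ of mass at least $\ep$, as in step a. In each dyadic interval that meets the set in question, choose one time $T-\tau$ of that set. For $L\ge2$, the corresponding annuli
\[
\{\sqrt\tau/L<|x-x_*|<L\sqrt\tau\}
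\]
overlap at most $C\log L$ times. Hence, with at most $CL\log L$ exceptions, the chosen $\tau$ satisfy $\tau\le\tau_0/L$ and their annuli have $\nu$-measure at most $1/L$.

If the theorem fails, then for each $L=n$ some solution has a chosen time $T-\tau$ that is not exceptional. Translate $(T,x_*)$ to the origin and rescale $\tau$ to $1$. After extraction, this gives a parabolic sequence with $m\ge\ep$ and $\|\nabla u_n(-1)\|_{L^2}\le K$. The inequality
\[
\int_{B(x,r)}|f|^2\le4r\|f\|_{L^2}\|\nabla f\|_{L^2}
\]
shows that $\mu_{-1}$ has no atoms. This contradicts Proposition \ref{rigid}(i).
\end{proof}

\section{Local-in-time theory}\label{s3}

\subsection{The localized virial estimate}
For a real weight $\phi\in C^4$ with bounded derivatives, $H^1$ solutions satisfy
\begin{align}
\frac d{dt}\int\phi\rho&=2\operatorname{Im}\int\bar u\,\nabla\phi\cdot\nabla u,\label{flux}\\
\frac{d^2}{dt^2}\int\phi\rho&=\int\Big(4\nabla^2\phi(\nabla\bar u,\nabla u)-\rho\,\Delta^2\phi-\frac4{d+2}|u|^q\Delta\phi\Big).\label{vir}
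\end{align}
The first identity holds for every bounded Lipschitz $\phi$.

\begin{proof}[Proof of Proposition \ref{virial}]
Let $\phi=\psi(|x|_A)$ and $w=\min\{(|x|_A-1)_+,1\}$. The eigenvalues of $2\,\mathrm{Id}-\nabla^2\phi$ are $2\eta(s)$ and $2\eta(s)+2s\eta'(s)$, where $s=|x|_A$. They lie between $cw^4$ and $Cw^3$. By \eqref{vir} and conservation of energy,
\begin{equation}\label{v2}
V_A''\le16E-c\int w^4|\nabla u|^2+C\int w^3|u|^q+CY_A .
\end{equation}
All constants in this proof depend only on $d$. The term $w^3|u|^q$ has to be absorbed by the term with the smaller weight $w^4$. This is possible after integration in time.

Cover $\{|x|_A\ge5/2\}$ by grid cubes of diameter $1/4$. By \eqref{GN} and \eqref{small},
\begin{equation}\label{far}
\int_{|x|_A\ge5/2}|u|^q\le C\ep_0^{2/d}\int w^4|\nabla u|^2+CY_A .
\end{equation}
Cover $\{1<|x|_A<5/2\}$ by Whitney balls $B$ with centers $x_B$ in this set and radii $r_B=(|x_B|_A-1)/10$. The doubles $2B$ have bounded overlap and lie in $\{1<|x|_A<3\}$, and $w\sim r_B$ on $2B$. For an interval $I\subset J$ with $|I|\le r_B^3$, put
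\begin{gather*}
P(I)=\int_I\!\int_B|u|^q,\qquad P^*(I)=\int_I\!\int_{2B}|u|^q,\\
G(I)=\int_I\!\int_{2B}|\nabla u|^2,\qquad m(I)=\frac1{|I|}\int_I\!\int_{2B}\rho\le\ep_0 .
\end{gather*}
Let $\chi$ be a cutoff that equals $1$ on $B$ and is supported in $2B$. Start from a time in $I$ at which the mass in $2B$ is at most $m(I)$, and place $[\Delta,\chi]u$ in $L^1_tL^2_x$. The Strichartz estimate gives
\[
\|\chi u\|_{L^q(I\times\R^d)}\le C\big(m(I)+r_BG(I)\big)^{1/2}+CP^*(I)^{4/(dq)}\|\chi u\|_{L^q(I\times\R^d)} .
\]
So if $\theta$ is small and $P^*(I)\le\theta^q$, then $P(I)\le C\theta^{q-2}(m(I)+r_BG(I))$. If $P^*(I)>\theta^q$, split $I$ into at most $2\theta^{-q}P^*(I)$ intervals of the previous kind and use $m\le\ep_0$ on each. In both cases
\[
P(I)\le C\theta^{q-2}\big(m(I)+r_BG(I)\big)+C\ep_0\theta^{-2}P^*(I).
\]
Divide $J$ into equal intervals $I$ with $\min(|J|,r_B^3/2)\le|I|\le r_B^3$. Then
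\[
r_B^3\sum_Im(I)\le(|J|^{-1}+2)\int_J\!\int_{2B}\rho .
\]
Multiply the bound for $P(I)$ by $r_B^3$, sum over $I$ and $B$, and add the time integral of \eqref{far}. This gives
\begin{multline*}
\int_J\!\int w^3|u|^q\le C(\theta^{q-2}+\ep_0^{2/d})\int_J\!\int w^4|\nabla u|^2\\
+C\ep_0\theta^{-2}\int_J\!\int w^3|u|^q+C(1+|J|)\sup_JY_A .
\end{multline*}
All terms are finite. Choose $\theta$ small, then $\ep_0$ small, and insert the result into \eqref{v2}.
\end{proof}

We record three consequences. Note that $0\le V_A\le4M$ and $Y_A\le C$. Suppose that \eqref{small} holds on $[t_0-s,t_0+s]$, where $s\le1$ and $E_+s\le1$. Integrating the proposition over symmetric intervals gives
\begin{equation}\label{second}
V_A(t_0+s)+V_A(t_0-s)-2V_A(t_0)\le Cs .
\end{equation}
Averaging it over $t_1\in[t_0-s,t_0-s/2]$ and $t_2\in[t_0+s/2,t_0+s]$ gives
\begin{equation}\label{middle}
\int_{t_0-s/2}^{t_0+s/2}D_A\,dt\le C/s .
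\end{equation}
Finally, a $1$-Lipschitz function can be changed by at most $3$ so that it becomes constant on each ball $B(a,3/2)$, $a\in A$, and remains $C$-Lipschitz. Hence \eqref{flux} gives, for any $t_1<t_2$,
\begin{equation}\label{WD}
\W(\rho(t_1),\rho(t_2))\le C+C\int_{t_1}^{t_2}D_A^{1/2}dt .
\end{equation}

\subsection{Choice of the centers}
Define
\[
\Phi(t,r)=\max_{A\text{ finite}}\big[\rho(t)(B(A,r))-\ep\,\#A\big]\in[0,M].
\]
The maximum is attained, since $\rho(t)\in L^1$ and only sets with $\#A\le M/\ep$ matter. Fix $L\ge20$ with $100M/L^2\le\ep/2$. We say that $(t_0,R,s)$ is \emph{saturated} if
\[
\sup_{|t-t_0|\le s}\Phi(t,10R)\le\Phi(t_0,10R/L)+\ep/2 .
\]
Given a saturated triple, rescale so that $R=1$, and let $A$ attain $\Phi(t_0,10/L)$. Set
\[
m=\rho(t_0)(B(A,10/L)),\qquad N(t)=\int\Big(1-\frac{\psi(|x|_A)}{\psi_\infty}\Big)\rho(t,x)\,dx,
\]
and $G_x=B(A,2)\cup B(x,1)$. Note that $N+V_A/\psi_\infty$ is constant in time.

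\begin{lemma}\label{centers}
\begin{enumerate}
\item[(a)] The set $A$ is separated, $\rho(t_0)(B(a,1))\ge\ep$ for every $a\in A$, and $N(t_0)\ge m-\ep/2$.
\item[(b)] For $|t-t_0|\le s$ and all $x$,
\[
N(t)\le\rho(t)(B(A,10))\le m+\ep/2,\qquad\rho(t)(B(A\cup\{x\},10))\le m+3\ep/2 .
\]
\item[(c)] Let $t$ be any time at which $N(t)\ge m-2\ep$ and $\sup_x\rho(t)(G_x)\le m+2\ep$. Then \eqref{small} holds at time $t$ with $\ep_0/2$ in place of $\ep_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two points of $A$ were within distance $8$, deleting one of them would give $\Phi(t_0,10)\ge\Phi(t_0,10/L)+\ep$, contrary to saturation. If $\rho(t_0)(B(a,1))<\ep$, deleting $a$ would contradict maximality. Also $N(t_0)\ge m(1-100/L^2)$. This proves (a).

For (b), use $A$ and $A\cup\{x\}$ as competitors in $\Phi(t,10)$.

For (c), observe that
\[
m-2\ep\le N(t)\le\rho(t)(B(A,2))-\tfrac14\rho(t)(\{1\le|x|_A<2\}).
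\]
So the shell $\{1\le|x|_A<2\}$ has mass at most $16\ep$, and $B(x,1)\setminus B(A,2)$ has mass at most $4\ep$. The sum is $\ep_0/2$.
\end{proof}

\subsection{Every interval contains a slow window}
We first prove the transport bound on an unspecified subinterval of definite length.

\begin{lemma}\label{slow}
Let $I$ be a compact interval in the lifespan with $E_+|I|\le1$. There is $[a,b]\subset I$ with $b-a\ge c|I|$ and $\W(\rho(a),\rho(b))\le C|I|^{1/2}$.
\end{lemma}

\begin{proof}
Let $\ell=\ell(d,M)$ be small, and put
\[
R_k=L^k(|I|/\ell)^{1/2},\qquad s_k=4^{-k-1}|I|.
\]
Let $t^0$ be the midpoint of $I$. If $(t^k,R_k,s_k)$ is not saturated, choose $t^{k+1}$ within $s_k$ of $t^k$ such that
\[
\Phi(t^{k+1},10R_{k+1}/L)>\Phi(t^k,10R_k/L)+\ep/2 .
\]
All these windows lie in $I$. Since $0\le\Phi\le M$, we reach a saturated triple with $k\le2M/\ep$. After rescaling it has the form $(t_0,1,s)$, with $c\ell\le s\le\ell$ and $E_+s\le1$.

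By Lemma \ref{centers}, \eqref{small} holds at $t_0$ with $\ep_0/2$. Suppose that it holds with $\ep_0$ on $[t_0-\sigma,t_0+\sigma]$ for some $\sigma\le s$. By \eqref{second} and Lemma \ref{centers}(a),(b),
\[
N(t_0\pm\sigma)\ge2N(t_0)-N(t_0\mp\sigma)-C\ell\ge m-3\ep/2-C\ell .
\]
Fix $\ell$ so that $C\ell\le\ep/2$. Then Lemma \ref{centers}(b),(c) gives \eqref{small} with $\ep_0/2$ at the times $t_0\pm\sigma$. The left side of \eqref{small} is continuous in $t$, so \eqref{small} holds on all of $[t_0-s,t_0+s]$.

Now \eqref{middle} and \eqref{WD} give $\W(\rho(t_0-s/2),\rho(t_0+s/2))\le C$. Undoing the scaling proves the lemma.
\end{proof}

\subsection{Transport and local smoothing}
By Proposition \ref{virial}, $V_A'$ is almost decreasing. So a bound for $V_A'$ on the slow windows becomes a bound at all times. This proves Theorem \ref{transport} together with the following estimate.

\begin{proposition}\label{smoothing}
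Suppose that $[t_0-r^2,t_0+r^2]$ lies in the lifespan and that $E_+r^2\le1$. Let $H=\{y:\rho(t_0)(B(y,r))\ge\ep\}$. Then
\[
\int_{|t-t_0|\le cr^2}\int_{\dist(x,H)>2r}|\nabla u|^2\,dx\,dt\le C .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{transport} and Proposition \ref{smoothing}]
Fix a time $t_0$ and $r>0$. Since $\Phi(t_0,\cdot)$ is monotone and bounded, one of the radii $R=L^{-k}r$, $0\le k\le2M/\ep$, makes $(t_0,R,0)$ saturated. Thus $cr\le R\le r$. Rescale so that $R=1$, and take $A$, $m$, $N$ as in Lemma \ref{centers}.

Suppose that \eqref{small} holds on $J=[t_0,t_1]$, where $s=|J|\le1$ and $E_+s\le1$. Apply Lemma \ref{slow} with the test function $\psi(|x|_A)$. By the mean value theorem, every interval $I\subset J$ contains a time at which $|V_A'|\le C|I|^{-1/2}$. For $\sigma\le s/2$, choose such times $t'\in[t_0+\sigma/2,t_0+\sigma]$ and $t''\in[t_1-\sigma,t_1-\sigma/2]$. Proposition \ref{virial} on $[t',t]$, $[t,t'']$ and $[t',t'']$ gives
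\[
\sup_{[t_0+\sigma,t_1-\sigma]}|V_A'|+\int_{t_0+\sigma}^{t_1-\sigma}D_A\,dt\le C\sigma^{-1/2}.
\]
Decompose $J$ dyadically according to the distance from its endpoints, and use the Cauchy--Schwarz inequality on each piece. We obtain
\begin{equation}\label{gain}
\int_J|V_A'|\,dt\le Cs^{1/2},\qquad\int_JD_A^{1/2}dt\le Cs^{1/4}.
\end{equation}
The first bound gives $N(t_1)\ge m-\ep/2-Cs^{1/2}$. The function $f=(1-\dist(\cdot,G_x))_+$ is constant on $B(A,2)$ and is supported in $B(A\cup\{x\},10)$. So \eqref{flux}, \eqref{gain} and Lemma \ref{centers}(b) give
\[
\rho(t_1)(G_x)\le\int f\rho(t_0)+Cs^{1/4}\le m+3\ep/2+Cs^{1/4}.
\]
If $s\le s_0$ for a small $s_0=s_0(d,M)$, Lemma \ref{centers}(c) improves \eqref{small} at $t_1$ to $\ep_0/2$. The same argument works backward in time. By continuity, \eqref{small} holds at all times $t$ of the lifespan with $|t-t_0|\le s_0$ and $E_+|t-t_0|\le1$.

For these times, \eqref{WD} and \eqref{gain} give $\W(\rho(t),\rho(t_0))\le C$. In the original variables this says
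\[
\W(\rho(t),\rho(t_0))\le Cr\qquad\text{if } |t-t_0|\le cr^2\text{ and }E_+|t-t_0|\le1 .
\]
Taking $r=C|t-t_0|^{1/2}$ proves Theorem \ref{transport} when $E_+|t-t'|\le1$. The general case follows by subdividing the time interval.

By Lemma \ref{centers}(a), the centers lie in $H$. Hence \eqref{middle} with $s=s_0$ gives Proposition \ref{smoothing}, whose left side is scale invariant.
\end{proof}

\section{Parabolic limits have no regular part}\label{s4}

In this section we prove Proposition \ref{rigid}. Fix a parabolic sequence $u_n$ with limit $(\mu_t)$. After extraction, $u_n$ converges weak-$*$ in $L^\infty_tL^2_x$, locally in time, to a function $U$. We have $|U(t)|^2\le\mu_t$ for a.e.\ $t$. Let
\[
\mathcal R=\{(t,x):t<0,\ \mu_t(\{x\})<\ep\}.
\]
By \eqref{sets} and \eqref{limit}, this set is open.

Proposition \ref{smoothing} and \eqref{GN} show that $u_n$ is bounded in $L^2_tH^1_x\cap L^q_{t,x}$ near each point of $\mathcal R$. By the equation and the Aubin--Lions lemma \cite{Si}, $u_n\to U$ in $L^2_{\loc}(\mathcal R)$. We call $U$ \emph{regular} in an open set if it belongs locally to $L^2_tH^1_x\cap L^q_{t,x}$ and solves \eqref{nls} there in the sense of distributions. We have shown that
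\begin{equation}\label{reg}
U\text{ is regular in }\mathcal R,\qquad d\mu_t\,dt=|U|^2dx\,dt\ \text{ on }\mathcal R .
\end{equation}

\subsection{Unique continuation}
We use the Carleman inequality of Ionescu and Kenig \cite[Theorem 2.1]{IK} in the following form. Let $\varphi$ be a fixed smooth function with $\varphi(0)=0$, such that $\varphi'$ is nonincreasing, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. Put
\[
\omega=\exp\big(\beta\lambda\varphi(x_1/\lambda)\big).
\]
Let $I$ be a compact interval. Suppose that $Z\in C(I;L^2)$ vanishes at both endpoints and that $(i\partial_t+\Delta)Z=F_1+F_2$, with $F_1\in L^{q'}_{t,x}$ and $F_2\in L^1_tL^2_x$. Then for $\beta\ge0$, and $\lambda$ large depending on $\beta$ and $I$,
\[
\|\omega Z\|_{L^q_{t,x}}\le C(d)\big(\|\omega F_1\|_{L^{q'}_{t,x}}+\|\omega F_2\|_{L^1_tL^2_x}\big).
\]

\begin{lemma}\label{half}
Let $Z\in C(I;L^2)\cap L^q_{t,x}$ vanish at both endpoints of $I$ and solve
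\[
(i\partial_t+\Delta)Z=pZ+f .
\]
Suppose that $\|p\|_{L^{(d+2)/2}_{t,x}}$ is smaller than a constant depending on $d$, and that $f\in L^1_tL^2_x$ is supported in $\{x_1\le a\}$. Then $Z=0$ for $x_1>a$.
\end{lemma}

\begin{proof}
The weight $\omega$ is bounded, so the term $pZ$ can be absorbed by H\"older's inequality. Since $\omega\le e^{\beta x_1}$, letting $\lambda\to\infty$ gives $\|e^{\beta x_1}Z\|_{L^q}\le Ce^{\beta a}\|f\|_{L^1L^2}$. Now let $\beta\to\infty$.
\end{proof}

\begin{lemma}\label{support}
There is $b$ such that $U=0$ for $|x|>(b+1)(1+|t|)$.
\end{lemma}

\begin{proof}
By \eqref{limit},
\begin{equation}\label{tail}
\mu_t(\{|x|\ge r\})\le C|t|^{1/2}/r .
\end{equation}
Hence $\{|x|>\kappa|t|^{1/2}\}\subset\mathcal R$ for some $\kappa=\kappa(d,M)$. Apply Proposition \ref{smoothing} to $u_n$ with $r=\sqrt\tau/2$, at boundedly many times in $[-2\tau,-\tau]$. Pass to the limit on compact sets. After enlarging $\kappa$, we get
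\begin{equation}\label{ext}
\int_{-2\tau}^{-\tau}\int_{|x|>\kappa\sqrt\tau}|\nabla U|^2\,dx\,dt\le C\qquad\text{for all }\tau>0 .
\end{equation}

Let $b\ge\kappa$ and $\Omega=\{t<0,\ x_1>b(1-t)\}$. By \eqref{GN} on half-spaces, \eqref{tail} and \eqref{ext},
\[
\iint_\Omega|U|^q\le C\sum_{\tau\in2^{\mathbb Z}}\Big(\frac{\sqrt\tau}{b(1+\tau)}\Big)^{2/d}\le Cb^{-2/d}.
\]
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Set $z=\chi\big(\frac{x_1}{1-t}-b\big)U$. Then
\[
(i\partial_t+\Delta)z=-\mathbf 1_\Omega|U|^{4/d}z+f,
\]
where $f$ is supported in $\{b\le x_1/(1-t)\le b+1\}$ and satisfies $|f|\le C_b(|U|+|\nabla U|)/(1-t)$. By \eqref{tail} and \eqref{ext},
\[
\|f\|_{L^1_tL^2_x}\le C_b\int_{-\infty}^0\frac{|t|^{1/4}\,dt}{(1+|t|)^{3/2}}+C_b\sum_{\tau\in2^{\mathbb Z}}\frac{\sqrt\tau}{1+\tau}<\infty .
\]
By Duhamel's formula and the Strichartz estimates, $z$ is continuous with values in $L^2$. By \eqref{tail}, $\|z(t)\|_{L^2}\to0$ both as $t\uparrow0$ and as $t\downarrow-\infty$.

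Define $Z$ on $(0,1)\times\R^d$ by the pseudoconformal transformation
\[
z(t,x)=(1-t)^{-d/2}e^{-i|x|^2/(4(1-t))}Z\Big(\frac1{1-t},\frac x{1-t}\Big).
\]
This preserves the $L^2_x$ and $L^q_{t,x}$ norms of the solution, the $L^{(d+2)/2}_{t,x}$ norm of the potential, and the $L^1_tL^2_x$ norm of the forcing. So $Z$ extends continuously by zero to both endpoints. For large $b$, Lemma \ref{half} applies with $a=b+1$ and gives $U=0$ for $x_1>(b+1)(1-t)$. The same holds in every direction.
\end{proof}

\begin{lemma}\label{hull}
Let $I\subset(-\infty,0)$ be an open interval, and let $\Gamma$ be a finite, possibly empty, family of continuous curves $\gamma:I\to\R^d$. Suppose that $U$ is regular in $I\times\R^d$ away from their graphs. If $(t,x)\in\supp U$ and $t\in I$, then $x$ belongs to the convex hull of $\{\gamma(t):\gamma\in\Gamma\}$.
\end{lemma}

\begin{proof}
Suppose that this fails at $(t_*,x_*)\in\supp U$. Then there are $a\ne x_*$ and $\sigma>0$ such that $|\gamma(t)-a|<|x_*-a|$ for all $\gamma\in\Gamma$ and $|t-t_*|\le\sigma$. By Lemma \ref{support}, the set $\supp U\cap\{|t-t_*|\le\sigma\}$ is compact. For large $\Lambda$, the function
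\[
|x-a|^2-\Lambda(t-t_*)^2
\]
attains its maximum over this set at a point $(t_0,x_0)$ with $|t_0-t_*|<\sigma$. Moreover $R:=|x_0-a|\ge|x_*-a|$, so $U$ is regular near $(t_0,x_0)$.

Choose coordinates in which $x_0=0$ and $a=-Re_1$. Put
\[
k(t)=\frac\Lambda{2R}\big((t-t_*)^2-(t_0-t_*)^2\big)+(t-t_0)^2 .
\]
Maximality says that, on $\supp U$ near $(t_0,0)$,
\[
x_1-k(t)\le-(t-t_0)^2-|x|^2/(2R).
\]
Let $\chi(t,x)$ be a cutoff with small support that equals $1$ near $(t_0,0)$. Then $[i\partial_t+\Delta,\chi]U$ belongs to $L^1_tL^2_x$ and is supported in $\{x_1-k(t)\le-\alpha\}$ for some $\alpha>0$. The function
\[
Z(t,y)=\exp\Big(-\frac i2k'(t)y_1-\frac i4\int_{t_0}^tk'^2\Big)\,(\chi U)(t,y+k(t)e_1)
\]
solves $(i\partial_t+\Delta)Z=pZ+f$. Here $f$ is supported in $\{y_1\le-\alpha\}$, and $p$ is the restriction of $k''y_1/2-|U|^{4/d}$ to the translated support of $\chi$.

As before, $Z$ is continuous in $L^2$. If the support of $\chi$ is small enough, then $p$ is small in $L^{(d+2)/2}_{t,x}$. Lemma \ref{half} gives $Z=0$ for $y_1>-\alpha$. Since $k(t_0)=0$, $U$ vanishes near $(t_0,x_0)$, which is a contradiction.
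\end{proof}

\subsection{The atoms move on H\"older curves}
It matters below that the constant $h$ in the next lemma does not depend on $\alpha$.

\begin{lemma}\label{curves}
There is $h=h(d,M)$ with the following property. For every $\alpha>0$, each open interval in $(-\infty,0)$ contains an open interval $I$ for which there are $r_0>0$ and finitely many curves $\gamma_i:I\to\R^d$ with disjoint graphs such that
\begin{enumerate}
\item[(a)] every point of $I\times\R^d$ that is not on a graph belongs to $\mathcal R$;
\item[(b)] $\mu_t(\{0<|x-\gamma_i(t)|\le r_0\})\le\alpha$ for all $t\in I$;
\item[(c)] $|\gamma_i(t)-\gamma_i(t')|\le h|t-t'|^{1/2}$ for all $t,t'\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[
\Psi(t)=\sum_x\big(\mu_t(\{x\})-\ep/2\big)_+ .
\]
At most $2M/\ep$ atoms contribute. By \eqref{tail} they stay in a bounded set, locally uniformly in $t$. Merging atoms can only increase the sum, so $\Psi$ is upper semicontinuous. By Baire's theorem it has a point of continuity $t_0$ in the given interval.

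Let $a_i$ be the atoms of $\mu_{t_0}$ whose masses $m_i$ exceed $\ep/2$. Let $\beta>0$ be small compared with $\alpha$, $\ep$ and $\min_i(m_i-\ep/2)$. Choose $r_0$ so that the balls $B(a_i,4r_0)$ are disjoint and $\mu_{t_0}(B(a_i,4r_0))\le m_i+\beta$. By \eqref{sets} and \eqref{limit}, the following hold for all $t$ in an interval $I$ around $t_0$:
\begin{itemize}
\item $\mu_t(B(a_i,3r_0))\le m_i+2\beta$;
\item each atom of $\mu_t$ outside $\bigcup_iB(a_i,r_0)$ has mass at most $\ep/2+2\beta$;
\item $\Psi(t)\ge\Psi(t_0)-\beta$.
\end{itemize}
Let $\Psi_i(t)$ be the contribution of $B(a_i,r_0)$ to $\Psi(t)$. Each $\Psi_i(t)$ is at most $m_i-\ep/2+2\beta$, and the remaining atoms contribute at most $C\beta$. Therefore
\[
\Psi_i(t)\ge m_i-\ep/2-C\beta>0 .
\]
If $B(a_i,r_0)$ contained two atoms heavier than $\ep/2$, we would have $\Psi_i(t)\le m_i+2\beta-\ep$, which is impossible. So it contains exactly one such atom $\gamma_i(t)$, and the mass of this atom is at least $m_i-C\beta$. Hence
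\[
\mu_t\big(B(a_i,3r_0)\setminus\{\gamma_i(t)\}\big)\le C\beta .
\]
This gives (a) and (b).

For (c), let $R=|\gamma_i(t)-\gamma_i(t')|$ and test \eqref{limit} with $(R-|x-\gamma_i(t)|)_+$. The result is $(\ep/2-C\beta)R\le C|t-t'|^{1/2}$.
\end{proof}

\subsection{A vertex is a removable singularity}

\begin{lemma}\label{remove}
Let $d\ge2$. There is $\alpha=\alpha(d,M)>0$ with the following property. Let $\gamma$ be one of the curves given by Lemma \ref{curves} for this $\alpha$. Suppose that for some open interval $I'\subset I$ and some unit vector $e$,
\[
U(t,x)=0\qquad\text{for } t\in I'\text{ and }(x-\gamma(t))\cdot e>0 .
\]
Then $U$ is regular near the graph of $\gamma|_{I'}$.
\end{lemma}

\begin{proof}
Write $\rr=|x-\gamma(t)|$. Let $\Theta=\vartheta^4$, where $\vartheta\in C_c^\infty(I')$ and $0\le\vartheta\le1$. We may decrease $r_0$ so that the closed $r_0^2$-neighborhood of $\supp\vartheta$ is contained in $I'$. All time integrals are taken over this neighborhood. We write $C_*$ for constants that may also depend on $\vartheta$ and $r_0$.

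Take $\alpha<\ep/4$. By Lemma \ref{curves}(b), for each $r\le r_0/4$ and all large $n$, the mass of $u_n(t)$ in $\{r/4\le\rr\le3.5\,r\}$ is at most $2\alpha$, uniformly in $t$. Apply Proposition \ref{smoothing} at radius $r/20$, on time intervals of length $cr^2$. By Lemma \ref{curves}(c), the curve moves by at most $r/20$ on each of them. Summing over the intervals gives the crude bound
\begin{equation}\label{crude}
\limsup_n\iint_{r\le\rr\le2r}|\nabla u_n|^2\le C_*r^{-2}.
\end{equation}

For small $\lambda>0$ let $w=\min\{1,(\rr/\lambda)^3\}$, and set
\[
X=\iint_{0<\rr<r_0/8}\Theta w|\nabla U|^2,\qquad Y=\iint_{0<\rr<r_0/8}\Theta w\,\rr^{-2}|U|^2 .
\]
Both are finite, by \eqref{crude} and the factor $\rr^3$. We bound each by the other, with constants independent of $\lambda$.

\smallskip
\noindent{\bf a. A Caccioppoli inequality.}
Extend $\gamma$ by constants outside $I$. Let $\gamma_r$ be its mollification at time scale $\ell r^2$, where $\ell=\ell(d,M)$ is small and $h\sqrt\ell\le1/20$. Then
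\[
|\gamma_r-\gamma|\le h\sqrt\ell\,r,\qquad|\gamma_r'|\le Cr^{-1},\qquad|\gamma_r''|\le Cr^{-3}.
\]
Define $G_0$ by $G_0(0)=G_0'(0)=0$ and $G_0''(s)=s^3/(1+s)^3$, and put $G(x)=\lambda^2G_0(|x|/\lambda)$. Its Hessian is comparable to $\min\{1,(|x|/\lambda)^3\}\,\mathrm{Id}$.

Let $r_k=2^{-k-3}r_0$. Let $(\beta_k)_{k\ge0}$ be a standard dyadic partition of unity on $\{0<|x|\le r_0/8\}$, with $\beta_k$ supported in $\{r_k/2\le|x|\le2r_k\}$. Set
\[
g(t,x)=\sum_{k=0}^N(G\beta_k)\big(x-\gamma_{r_k}(t)\big).
\]
This function is smooth and is supported in $\{r_N/4\le\rr\le r_0/2\}$. It satisfies
\[
|\partial_t^a\nabla^jg|\le Cw\,\rr^{2-j-2a}\qquad(j+2a\le4).
\]
On $\{2r_N\le\rr\le r_0/8\}$, its Hessian differs from $\nabla^2G(x-\gamma(t))$ by at most $C(d)h\sqrt\ell\,w$. We fix $\ell$ so small that $\nabla^2g\ge cw\,\mathrm{Id}$ on this set.

Integrating \eqref{vir} against test functions of time, we get for every $\phi\in C_c^\infty(\R^{1+d})$
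\[
\iint\phi_{tt}\rho_n=\iint\Big(4\nabla^2\phi(\nabla\bar u_n,\nabla u_n)-\rho_n\Delta^2\phi-\frac4{d+2}|u_n|^q\Delta\phi\Big).
\]
Take $\phi=\Theta g$, so that $|\phi_{tt}|\le C\Theta w\,\rr^{-2}+C_*$. Apply \eqref{GN} on dyadic annuli. For large $n$, it bounds the nonlinear term by
\[
C\alpha^{2/d}\iint_{r_N/4\le\rr\le r_0/2}\Theta w\big(|\nabla u_n|^2+\rr^{-2}|u_n|^2\big).
\]
For small $\alpha$, the gradient part is absorbed on the set where $g$ is convex. By \eqref{crude}, as $n\to\infty$ the region $\rr\ge r_0/8$ contributes at most $C_*$, and the gradient terms in the region $\rr\le2r_N$ contribute at most $C_*\lambda^{-3}r_N$. Let $n\to\infty$, using the strong convergence of $u_n$ and the weak convergence of $\nabla u_n$ in $L^2_{\loc}(\mathcal R)$. Then let $N\to\infty$. We obtain
\begin{equation}\label{cacc}
X\le C_1Y+C_*,\qquad C_1=C_1(d,M).
\end{equation}

\smallskip
\noindent{\bf b. A Hardy inequality with a small constant.}
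Let $\mathcal A=\{1/2<|x|<4\}$ and $\mathcal Q=(0,\ell)\times\mathcal A$. We claim that for each $\sigma>0$ there is $C_\sigma$ such that
\begin{equation}\label{holm}
\|v\|_{L^2(\mathcal Q)}\le\sigma\|\nabla v\|_{L^2(\mathcal Q)}+C_\sigma\|(i\partial_t+\Delta)v\|_{L^1(\mathcal Q)}
\end{equation}
for all $v\in L^2_tH^1_x(\mathcal Q)$ that vanish on $(0,\ell)\times B(2e,1/2)$.

If this fails, normalize a sequence of counterexamples in $L^2(\mathcal Q)$. By the Aubin--Lions lemma, a subsequence converges strongly to a nonzero solution of the free equation that vanishes on $(0,\ell)\times B(2e,1/2)$. The characteristic hyperplanes are $\{t=\text{const}\}$, and $\mathcal A$ is connected because $d\ge2$. So this contradicts Holmgren's theorem \cite[Theorem 8.6.8]{Ho}.

Next, we have
\[
\big\||v|^{4/d}v\big\|_{L^1(\mathcal A)}\le C\|v\|_{L^2(\mathcal A)}^{4/d}\|v\|_{H^1(\mathcal A)} .
\]
For $d=2$ this is a Gagliardo--Nirenberg inequality. For $d\ge3$ it follows from H\"older's inequality and $H^1(\mathcal A)\subset L^{d/(d-2)}(\mathcal A)$.

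Let $r\le r_0/16$ be dyadic, let $J=(t_J,t_J+\ell r^2)$, and set
\[
\mathcal Q_{r,J}=J\times(\gamma(t_J)+r\mathcal A).
\]
This box contains $\{t\in J,\ r\le\rr\le2r\}$, and $\rr\sim r$ on it. By hypothesis, $U$ vanishes on $J\times B(\gamma(t_J)+2re,r/2)$. At a.e.\ time, the mass of $U$ in the box is at most $\alpha$. So if $\alpha$ is small in terms of $\sigma$, the rescaled form of \eqref{holm} gives
\[
r^{-2}\iint_{\mathcal Q_{r,J}}|U|^2\le C\sigma^2\iint_{\mathcal Q_{r,J}}|\nabla U|^2 .
\]
For $t,t'\in J$ we have $\Theta(t)\le8\Theta(t')+C_*r^8$. Insert the weight $\Theta w$, and sum over a partition into intervals $J$ and over $r$. The errors containing $r^8$ are summable by \eqref{crude}. This gives
\begin{equation}\label{hardy}
Y\le C\sigma^2X+C_* .
\end{equation}

\smallskip
\noindent{\bf c. Conclusion.}
Choose $\sigma$ so that $CC_1\sigma^2\le1/2$, and then choose $\alpha$. Both depend only on $d$ and $M$. By \eqref{cacc} and \eqref{hardy}, $X+Y\le C_*$. Letting $\lambda\to0$, we find
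\begin{equation}\label{finite}
\iint_{0<\rr<r_0/8}\Theta\big(|\nabla U|^2+\rr^{-2}|U|^2\big)<\infty .
\end{equation}

Let $\zeta_r=\zeta((x-\gamma_r(t))/r)$, where $\zeta$ is smooth, vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. By \eqref{finite}, $\zeta_rU\to U$ in $L^2_tH^1_x$ near the graph, locally in $\{\Theta>0\}$. Thus $U$ belongs to that space, and to $L^q_{t,x}$ by \eqref{GN}.

Finally, test the equation against $\zeta_r\phi$, where $\phi$ is smooth and supported near the graph in $\{\Theta>0\}$. The terms in which a derivative falls on $\zeta_r$ are bounded by
\[
C_\phi r^{-2}\iint_{\supp\phi\,\cap\,\{\rr\sim r\}}|U|\le C_\phi r^{d/2-1}\Big(\iint_{\rr\sim r}\Theta\,\rr^{-2}|U|^2\Big)^{1/2}.
\]
This tends to zero because $d\ge2$. So the equation holds across the graph. Since $\vartheta$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}

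(i) Suppose that $\mu_{t_0}$ has no atom of mass at least $\ep$. Since $\mathcal R$ is open and \eqref{tail} holds, $I\times\R^d\subset\mathcal R$ for some interval $I$ around $t_0$. Lemma \ref{hull} with $\Gamma=\emptyset$ gives $U=0$ on $I\times\R^d$. By \eqref{reg}, $\mu_t=0$ for a.e.\ $t\in I$. This contradicts $\mu_t(\R^d)=m>0$.

\smallskip
(ii) In an arbitrary open interval, apply Lemma \ref{curves} with the value of $\alpha$ from Lemma \ref{remove}. Let $\Gamma$ be the resulting family of curves. Then $U$ is regular away from their graphs.

Suppose that $\Gamma$ is not empty. After shrinking the interval, there are a unit vector $e$ and $\gamma\in\Gamma$ such that $\gamma(t)\cdot e>\tilde\gamma(t)\cdot e$ for all other $\tilde\gamma\in\Gamma$ and all $t$. By Lemma \ref{hull}, $U=0$ where $(x-\gamma(t))\cdot e>0$. By Lemma \ref{remove}, $U$ is regular across $\gamma$, so we may delete $\gamma$ from $\Gamma$.

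After finitely many such steps $\Gamma$ is empty, and Lemma \ref{hull} gives $U=0$ on an open interval $I'$. By \eqref{reg} and continuity in $t$, for every $t\in I'$ the measure $\mu_t$ is supported on the finitely many points $\gamma_i(t)$.

\smallskip
(iii) Let $A$ be the finite set. Then $(-\infty,0)\times(\R^d\setminus A)\subset\mathcal R$. On this set $u_n\to0$ in $L^2_{\loc}$, while $\nabla u_n$ is bounded in $L^2_{\loc}$. Let $\phi\in C_c^\infty(\R^d)$ be constant near each point of $A$. By \eqref{flux}, $\int\phi\,d\mu_t$ does not depend on $t$. Hence $\mu_t$ does not depend on $t$, and $\mu_t=\mu_0=m\delta_0$ by \eqref{limit}. \qed

\end{document}
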